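# Global regularity for the half-wave maps equation and the sharp threshold $H^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the energy-critical half-wave maps equation, on the line or the circle, never blow up. More precisely, for $s>1/2$ the equation is globally well-posed in $H^s$ if and only if $s\ge1$. This settles a problem posed by Gérard and Lenzmann. On the line we also show that generic $H^s$ data with $1/2<s<1$ immediately lose all regularity above $H^{1/2}$, and that generic smooth solutions have superpolynomially growing Sobolev norms along a sequence of times. The ill-posedness and growth proofs use a spin-pole ansatz, as for the spin Benjamin–Ono equation of Berntson, Langmann and Lenells.

## 1. Introduction

Let $\mathbb X=\mathbb R$ or $\mathbb T=\mathbb R/2\pi\mathbb Z$. The half-wave maps equation [ZS, LS] is $u_t=u\times|D|u$ for $u:\mathbb R\times\mathbb X\to\mathbb S^2$. Its conserved energy $\frac12\|u\|_{\dot H^{1/2}}^2$ is scale invariant. Using the Pauli matrices, it becomes
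$$U_t=-\tfrac i2[U,|D|U]. \tag{1}$$
We study (1) with values in any complex Grassmannian
$$\mathrm{Gr}=\{U\in\mathbb C^{d\times d}:U=U^*,\ U^2=1,\ \operatorname{tr}U=d-2p\},\qquad 1\le p\le d-1.$$
The sphere is the case $d=2$. Fix $\sigma\in\mathrm{Gr}$ and always write $U=\sigma+V$. Let $X^s$ be the set of maps $U:\mathbb X\to\mathrm{Gr}$ with $V\in H^s$, and let $X^\infty=\bigcap_sX^s$. These are complete metric spaces.

### Previous results

- Equation (1) has a Lax pair [GL0] and is locally well-posed in $X^s$ for $s>3/2$ [GL1, GL2].
- Rational data give global smooth solutions. Their Sobolev norms stay bounded on $\mathbb T$ [GL2], and on $\mathbb R$ if the Lax operator has simple discrete spectrum [GL1]. Tang and Tian [TT] construct some non-rational global smooth solutions near rational ones.
- The rational flow extends continuously to $X^{1/2}$. This is due to Gérard and Lenzmann on $\mathbb T$ [GL2]. On $\mathbb R$ it was announced in [GL2] and proved in [TT], together with ill-posedness for $s<1/2$ and soliton resolution in the energy norm under spectral assumptions.

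These results do not exclude that a smooth solution becomes singular in finite time, even for data close to a constant. The small-data theory in high dimensions [KS] relies on dispersion, which is absent here. In [GL2, end of §2], Gérard and Lenzmann ask how the $H^s$ norms of non-rational solutions behave. They also pose the problem of proving or disproving global well-posedness in $H^s$ for $s>1/2$.

### New results

**Theorem A (global regularity).** Let $\mathbb X=\mathbb R$ or $\mathbb T$, and $s\ge1$. Every $U_0\in X^s$ gives a solution $U\in C(\mathbb R;X^s)$ of (1), unique in $L^\infty_{\rm loc}(\mathbb R;X^1)$. For each $\tau>0$, the solution map $X^s\to C([-\tau,\tau];X^s)$ is continuous. If $s>1$, it maps bounded sets to bounded sets. In particular, all data in $X^\infty$ give global smooth solutions.

**Theorem B (sharpness).** Let $1/2<s<1$.

(i) Let $\mathbb X=\mathbb R$ or $\mathbb T$, $r>1/2$ and $t_0>0$. There are smooth solutions with $\|V_n(0)\|_{H^s}\to0$ and $\|V_n(t_0)\|_{H^r}\to\infty$.

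(ii) Let $\mathbb X=\mathbb R$. For $U_0$ in a dense $G_\delta$ subset of $X^s$, we have $U(t)\notin X^r$ for every $r>1/2$ and every rational $t>0$.

In (ii), $U(t)$ is the limit of smooth solutions defined in §7. It coincides with the energy-space solution of [TT].

**Theorem C (generic turbulence).** Let $\mathbb X=\mathbb R$. For $U_0$ in a dense $G_\delta$ subset of $X^\infty$,
$$\limsup_{t\to+\infty}\,t^{-m}\|V(t)\|_{H^r}=\infty\qquad\text{for all }r>\tfrac12\text{ and }m\ge0.$$

### Method

Let $\Pi$ be the projection onto nonnegative frequencies, and put $f^+=\Pi f$ and $f^-=f-f^+$. Berntson, Langmann and Lenells [BLL] introduced the spin Benjamin–Ono equation
$$U_t+\{U,U_x\}+HU_{xx}+i[U,HU_x]=0,$$
where $HU_x=i(U_x^+-U_x^-)=-|D|U$. Their idea is to join the half-wave maps commutator to the matrix Burgers term $\{U,U_x\}$, and to solve the resulting equation by a spin-pole ansatz. The Burgers term vanishes when $U^2=1$. Adding $\mp\frac12\{U,U_x\}$ to (1) gives two equivalent forms:
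$$U_t=-(UU_x^++U_x^-U),\qquad\qquad U_t=U_x^+U+UU_x^-. \tag{2}$$
The second is the dispersionless spin Benjamin–Ono equation, up to a linear change of time.

The first form is a transport equation on the Hardy space, whose velocity is the Toeplitz operator $T$ with symbol $U$. Our main new estimate (§4) exploits the fact that $T^2-1$ is smoothing, so that high frequencies travel with the constant speeds $\pm1$. It gives a pointwise bound on the energy density, which controls all higher norms by §2. The second form gives spin-pole solutions. Collisions of $N$ nearly parallel poles then yield Theorems B and C.

**Notation.** We write $|\cdot|$ for the Frobenius norm and $\|\cdot\|$ for the $L^2$ norm. On $\mathbb R$, $\hat f(\xi)=\int e^{-ix\xi}f\,dx$. On $\mathbb T$, $\hat f$ denotes the Fourier coefficients, and frequency integrals are sums. The operators $P_{\le\Lambda}$ and $P_{>\Lambda}$ are sharp cutoffs in $|\xi|$. A smooth solution is one in $C(I;X^\infty)$ for a time interval $I$.

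## 2. The energy density controls regularity

Extending $U$ periodically if $\mathbb X=\mathbb T$, define
$$e_U(x)=\int_{\mathbb R}\frac{|U(x)-U(y)|^2}{(x-y)^2}\,dy.$$
Hardy's inequality gives $\|e_U\|_\infty\lesssim\|U_x\|^2$.

The form $\omega(a,b,c)=-\frac i2\operatorname{tr}(a[b,c])$ is alternating. Given $U\in\mathrm{Gr}$, write $a=a^\top+a^\perp$, where $a^\perp=\frac12U\{U,a\}$ commutes with $U$ and $a^\top$ anticommutes with $U$. Conjugation by $U$ shows that $\omega(a^\top,b^\top,c^\top)=0$. Hence
$$|\omega(a,b,c)|\lesssim|\{U,a\}||b||c|+|a||\{U,b\}||c|+|a||b||\{U,c\}|. \tag{3}$$

**Lemma 1.** Let $U,\tilde U\in X^1$ and $\mathcal I(w)=\int\omega(w,U,|D|w)\,dx$.

(a) If $w=U-\tilde U$, then $|\mathcal I(w)|\lesssim(\|e_U\|_\infty+\|e_{\tilde U}\|_\infty)\|w\|^2$.

(b) If $w\in H^1$ and $\{U,w\}=0$, then $|\mathcal I(w)|\lesssim\|e_U\|_\infty\|w\|^2$.

*Proof.* Write $\delta f=f(x)-f(y)$. The singular integral formula for $|D|$ and the alternation of $\omega$ give
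$$\mathcal I(w)=\frac1{2\pi}\int_{\mathbb X}\int_{\mathbb R}\frac{\omega(w(x),\delta U,\delta w)}{(x-y)^2}\,dy\,dx.$$
We have
$$\{U(x),\delta U\}=(\delta U)^2,\qquad\{U(x),\delta w\}=\delta(\{U,w\})-\{\delta U,w(y)\}.$$
Put $m=|w(x)|+|w(y)|$. In case (a) put $\rho=|\delta U|+|\delta\tilde U|$, and note that $\{U,w\}=w^2$ and $|\delta w|\le\min(m,\rho)$. In case (b) put $\rho=|\delta U|$. In both cases, (3) at the point $U(x)$ bounds the numerator by $Cm^2\rho^2$. Now integrate, using the symmetry in $x$ and $y$. ∎

If $U,\tilde U\in L^\infty(I;X^1)$ are solutions and $w=U-\tilde U$, then $\frac12\frac d{dt}\|w\|^2=\mathcal I(w)$. Therefore
$$\|w(t)\|\le\|w(0)\|\exp\Big(C\Big|\int_0^t\big(\|e_U\|_\infty+\|e_{\tilde U}\|_\infty\big)dt'\Big|\Big). \tag{4}$$
This proves the uniqueness in Theorem A. Taking $\tilde U=\sigma$, and then $\tilde U=U(t,\cdot+h)$ with $h\to0$, gives
$$\|V(t)\|_{H^1}\le\|V_0\|_{H^1}\exp\Big(C\Big|\int_0^t\|e_U\|_\infty\,dt'\Big|\Big). \tag{5}$$

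**Lemma 2.** For a smooth solution, let $\nu_k=\|\partial_x^kV\|$ and $\mu=\|\widehat{U_x}\|_{L^1}$, so that $\mu^2\lesssim\nu_1\nu_2$. Then
$$\Big|\frac d{dt}\nu_k^2\Big|\lesssim_k\mu\,\nu_k^2\quad(k\ge0),\qquad\qquad\Big|\frac d{dt}\nu_2^2\Big|\lesssim\nu_1^2\nu_2^2. \tag{6}$$

*Proof.* The symbol $|\xi|$ is 1-Lipschitz, so Young's inequality gives
$$\big\||D|(Ug)-U|D|g\big\|+\big\||D|(gU)-(|D|g)U\big\|\lesssim\mu\|g\|. \tag{7}$$
With $w=\partial^kV$,
$$\frac12\frac d{dt}\nu_k^2=\mathcal I(w)+\sum_{j=1}^{k-1}\binom kj\int\omega(w,\partial^jU,|D|\partial^{k-j}U)\,dx.$$
The operator $\mathcal A=-\frac i2[U,\cdot\,]$ is skew-adjoint. Hence $\mathcal I(w)=\frac12\langle w,[\mathcal A,|D|]w\rangle=O(\mu\nu_k^2)$ by (7). The other terms obey the same bound, by Young's inequality and $|\xi|^j|\eta|^{k+1-j}\le|\xi||\eta|^k+|\xi|^k|\eta|$.

Now let $k=2$. From $\{U,U_x\}=0$ we get $\{U,w\}=-2U_x^2$. Together with (7), this gives
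$$\|\{U,w\}\|+\|\{U,|D|U_x\}\|\lesssim\mu\nu_1.$$
By (3), $\int\omega(w,U_x,|D|U_x)\,dx=O(\mu^2\nu_1\nu_2)$. Since $[U,w^\perp]=0$,
$$\mathcal I(w)=\mathcal I(w^\top)+\int\omega(w^\top,U,|D|w^\perp)\,dx.$$
The first term is $O(\nu_1^2\nu_2^2)$ by Lemma 1(b). For the second, (7) gives $\|[U,|D|w^\perp]\|\lesssim\mu\|w^\perp\|\lesssim\mu^2\nu_1$. Finally, $\mu^2\nu_1\nu_2\lesssim\nu_1^2\nu_2^2$. ∎

Local existence follows in the usual way. Replace $|D|$ in (1) by $\min(|D|,n)$. This gives an ODE in $\sigma+H^k$ which preserves $\mathrm{Gr}$, and the first estimate in (6) holds for it uniformly in $n$. By compactness, smooth data have a smooth solution for a time depending only on $\|V_0\|_{H^2}$.

By (5) and (6), *a smooth solution continues as long as $\|e_U\|_\infty$ stays bounded*.

## 3. The energy density as a resolvent norm

The Lax formulas in this section are due to Gérard and Lenzmann [GL1, GL2]. See [G] for the Lax pair of the spin Benjamin–Ono equation. We derive what we need from (2).

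Let $\mathcal H=\Pi L^2(\mathbb X;\mathbb C^{d\times d})$. We identify its elements with holomorphic functions on the upper half-plane or the unit disc, and $z$ denotes a point of that domain. Put $T_bf=\Pi(bf)$. For $U_0\in X^1$, let $T=T_{U_0}$, a self-adjoint contraction.

**On $\mathbb R$.** Define the closed operator $G$ by $\widehat{Gf}=i\partial_\xi\hat f$ on $(0,\infty)$, with domain $\{f:\hat f\in H^1(0,\infty)\}$. Put $\ell f=\hat f(0+)/2\pi i$. Then
$$Gf=xf+\ell f,\qquad\operatorname{Im}\langle Gf,f\rangle=-\pi|\ell f|^2,\qquad R_zf:=(G-z)^{-1}f=\frac{f-f(z)}{x-z}.$$
In particular, for real $t$, the operator $G+tT-z$ has an inverse of norm at most $1/\operatorname{Im}z$.

If $f\in\operatorname{dom}G$, then $xV_0f=V_0(Gf-\ell f)\in L^2$, so $G\Pi(V_0f)=\Pi(xV_0f)$. Thus $T$ preserves $\operatorname{dom}G$, and
$$[G,T]f=-V_0^+\,\ell f. \tag{8}$$

**On $\mathbb T$.** Let $S^*f=\Pi(e^{-ix}f)$ and $R_z=(1-zS^*)^{-1}$. Writing $f=e^{ix}S^*f+\hat f(0)$ gives
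$$[S^*,T]f=(S^*U_0^+)\hat f(0). \tag{9}$$

In the two cases, define
$$f_{t,z}=(G+tT-z)^{-1}V_0^+\quad(\mathbb R),\qquad\qquad f_{t,z}=(1-ze^{-itT}S^*)^{-1}U_0^+\quad(\mathbb T).$$

**Lemma 3.** A smooth solution satisfies $\|e_{U(t)}\|_\infty\le4\sup_z\|f_{t,z}\|^2$.

*Proof.* Set
$$B=-(T_U\partial_x+T_{U_x^-})=-(\partial_xT_U-T_{U_x^+}).$$
This operator is skew-symmetric, and $[\partial_x^k,B]$ has order $k$. By the standard energy method, $W'=BW$, $W(0)=1$ defines a unitary propagator on $\mathcal H$ which preserves each $H^k$ (see also [GL1, GL2]). By (2),
$$[B,T_U]=-T_{U_x^-}T_U-T_UT_{U_x^+}=T_{U_t}.$$
Hence $W^*T_UW=T$.

On $\mathbb R$, projecting (2) gives $V_t^+=BV^+$, so $V^+(t)=WV_0^+$. Note that $R_z\Pi h=\Pi(h/(x-z))$ for $h\in L^2$. Substituting $f=(x-z)R_zf+f(z)$ in $R_zBf$ therefore gives $[R_z,B]=-R_zT_UR_z$.

It follows that $W^*R_zW$ solves $\rho'=-\rho T\rho$ with $\rho(0)=R_z$. So does $(G+tT-z)^{-1}$, and the two agree by Gronwall's inequality. Thus
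$$\frac{V^+(t)-V^+(t,z)}{x-z}=Wf_{t,z}.$$

On $\mathbb T$, $B$ annihilates constants, so $W$ fixes them and $U^+(t)=T_U1=WU_0^+$. Substituting $f=e^{ix}S^*f+\hat f(0)$ in $S^*Bf$ gives $[S^*,B]=-iT_US^*$. Hence $W^*S^*W=e^{-itT}S^*$, and
$$\frac{U^+(t)-U^+(t,z)}{e^{ix}-z}=S^*R_zU^+(t)=S^*Wf_{t,z}.$$

In both cases $|\delta U|\le2|\delta V^+|$. Let $z$ tend to the boundary and apply Fatou's lemma. On $\mathbb T$, use also $\sum_k(x-y+2\pi k)^{-2}=|e^{ix}-e^{iy}|^{-2}$. ∎

Later we use the explicit formulas of [GL1, GL2], valid for smooth solutions:
$$V^+(t,z)=\ell f_{t,z}\quad(\mathbb R),\qquad\quad\hat U(t,n)=\big((e^{-itT}S^*)^nU_0^+\big)^{\wedge}(0)\quad(\mathbb T,\ n\ge0). \tag{10}$$

## 4. A resolvent bound up to the boundary

Call $\mathcal F\subset X^1$ *tight* if it is bounded and $\sup_{U\in\mathcal F}\|P_{>\Lambda}U_x\|\to0$ as $\Lambda\to\infty$. Relatively compact subsets of $X^1$ are tight, and so are bounded subsets of $X^s$ for $s>1$.

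**Proposition 4.** If $\mathcal F$ is tight and $\tau>0$, then $\|f_{t,z}\|$ is bounded uniformly in $U_0\in\mathcal F$, $|t|\le\tau$ and $z$.

*Proof.* Constants may depend on $\mathcal F$ and $\tau$.

**Step 1: a frequency envelope.** Let $a=|\hat V_0|$, an even function. For $\xi\ge0$ put
$$A(\xi)=\int_\xi^\infty a,\qquad\qquad\mathcal Jg(\xi)=\int_\xi^\infty|\hat g|.$$
Then $A$ is nonincreasing and $A(0)\lesssim1$. The dual Hardy inequality gives
$$\|A\|_{L^2(\xi>\Lambda)}\lesssim\|P_{>\Lambda}\partial_xU_0\|. \tag{11}$$
In particular $\|A\|_{L^2}\lesssim1$. We claim that $f=f_{t,z}$ satisfies
$$|\hat f(\xi)|\lesssim A(\xi)\,(1+\|f\|)\qquad(\xi\ge1). \tag{12}$$

We need two estimates. First, $\widehat{R_zg}(\xi)$ equals $i\int_0^\infty e^{iz\eta}\hat g(\xi+\eta)\,d\eta$ on $\mathbb R$, and $\sum_{\eta\ge0}z^\eta\hat g(\xi+\eta)$ on $\mathbb T$. So for every $z$,
$$|\widehat{R_zg}|\le\mathcal Jg. \tag{13}$$
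Second, $U_0^2=1$ gives $K:=1-T^2=\Pi V_0(1-\Pi)V_0$ on $\mathcal H$. Hence
$$|\widehat{Kg}(\xi)|\lesssim\int_0^\infty\!\!\int_0^\infty a(\xi+\eta)\,a(\eta+\zeta)\,|\hat g(\zeta)|\,d\eta\,d\zeta.$$
Integrating in $\xi$ and using $A(\xi+\eta)\le A(\xi)$, we obtain
$$\mathcal J(Kg)(\xi)\lesssim A(\xi)\int_0^\infty A|\hat g|\lesssim A(\xi)\|g\|. \tag{14}$$

*The line.* We have $(G+tT-z)f=V_0^+$. Pairing with $f$ and taking imaginary parts gives $\pi|\ell f|^2\le\|V_0^+\|\|f\|$. Now apply $1\pm T$ to the equation. By (8) and $(1\pm T)T=\pm(1\pm T)\mp K$,
$$(G\pm t-z)(1\pm T)f=(1\pm T)V_0^+\mp V_0^+\,\ell f\pm tKf. \tag{15}$$
Since $U_0V_0=-V_0\sigma$, we have $TV_0^+=-V_0^+\sigma-\Pi(V_0^+V_0^-)$. Therefore $\mathcal J(TV_0^+)\lesssim(1+A(0))A$.

With (14), this shows that $\mathcal J$ of the right side of (15) is $O(A(1+\|f\|))$. Apply $R_{z\mp t}$, use (13), and add the results for the two signs. This proves (12).

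*The circle.* We have $(e^{itT}-zS^*)f=e^{itT}U_0^+$. The functions $\phi_\pm(\lambda)=(e^{it\lambda}-e^{\pm it})/(1\mp\lambda)$ are bounded by $|t|$, and
$$(1\pm T)e^{itT}=e^{\pm it}(1\pm T)+K\phi_\pm(T).$$
Applying $1\pm T$ and using (9), we get
$$(e^{\pm it}-zS^*)(1\pm T)f=e^{\pm it}(1\pm T)U_0^++K\phi_\pm(T)(U_0^+-f)\mp z(S^*U_0^+)\hat f(0).$$
Here $TU_0^+=T^21=1-K1$. So (13) and (14) again give (12).

**Step 2: compactness.** Suppose that $\|f_n\|\to\infty$ for some data $U_{0,n}\in\mathcal F$ and parameters $t_n,z_n$. Then $\operatorname{Im}z_n\to0$ on $\mathbb R$, and $|z_n|\to1$ on $\mathbb T$. On $\mathbb R$ we translate the data so that $\operatorname{Re}z_n=0$. This preserves tightness.

Pass to a subsequence such that $t_n\to t$, $z_n\to z$, and $V_{0,n}\to V_0$ weakly in $H^1$ and locally uniformly. Then $U_0=\sigma+V_0\in X^1$, and $T_n\to T=T_{U_0}$ strongly.

Put $g_n=f_n/\|f_n\|$. By (11) and (12), $\|P_{>\Lambda}g_n\|\to0$ as $\Lambda\to\infty$, uniformly in $n$. On $\mathbb T$ this makes $(g_n)$ relatively compact. On $\mathbb R$ the equation bounds $\|Gg_n\|$, so $\hat g_n$ is bounded in $H^1(0,\infty)$, and Rellich's theorem gives the same conclusion. A limit point $g$ has norm one and lies in
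$$\mathcal N=\ker(G+tT)\quad(\mathbb R),\qquad\qquad\mathcal N=\ker(e^{itT}-zS^*),\ \ |z|=1\quad(\mathbb T).$$

**Step 3: $\mathcal N=\{0\}$.** We exclude boundary eigenvalues using the commutator identities, as in [GL1, GL2]. Let $g\in\mathcal N$.

On $\mathbb R$, taking imaginary parts gives $\ell g=0$. By (8), $Tg\in\mathcal N$, so $xg=Gg=-tTg\in\mathcal N$. Iterating, $\|x^ng\|\le|t|^n\|g\|$ for all $n$. Thus $g$ vanishes for $|x|>|t|$. A Hardy function with this property is zero.

On $\mathbb T$, $\|S^*g\|=\|g\|$ forces $\hat g(0)=0$. By (9), $Tg\in\mathcal N$. Since $\mathcal N$ is closed, $S^*g=\bar ze^{itT}g\in\mathcal N$. Iterating, all Fourier coefficients of $g$ vanish.

This contradicts Step 2. ∎

## 5. Proof of Theorem A

By Lemma 3, Proposition 4 and the continuation criterion of §2, smooth solutions are global. By (5), smooth data in a tight family give solutions that are uniformly bounded in $X^1$ for $|t|\le\tau$.

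For general data we use a Bona–Smith argument [BS]. The matrix sign function $\operatorname{sgn}$ is a smooth retraction onto $\mathrm{Gr}$ from a neighbourhood in the Hermitian matrices.

Let $\mathcal B\subset X^s$ be compact, or merely bounded if $s>1$. For $U_0\in\mathcal B$ and $j\ge j_0(\mathcal B)$, put
$$U_0^j=\operatorname{sgn}(\sigma+P_{\le2^j}V_0)\in X^\infty.$$
Let $k=\lfloor s\rfloor+1$. The standard composition estimates give
$$\|U_0^j-U_0\|\lesssim\|P_{>2^j}V_0\|,\qquad\|V_0^j\|_{H^k}\lesssim\|P_{\le2^j}V_0\|_{H^k}.$$
The family of all $U_0^j$ is bounded in $X^s$, and it is relatively compact if $s=1$. So it is tight, and the solutions $U^j$ are uniformly bounded in $X^1$ on $[-\tau,\tau]$.

On this interval, (6) gives $\|V^j(t)\|_{H^k}\lesssim\|V_0^j\|_{H^k}$. Indeed, for $k=2$ this follows from the second estimate. For $k\ge3$ the data are bounded in $H^2$, so the second estimate bounds $\mu$ and the first one applies.

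By (4), $U^j$ converges in $C_tL^2$ to a solution $U\in L^\infty_tX^1$. Also by (4), the map $U_0\mapsto U$ is Lipschitz on $\mathcal B$ for the $L^2$ distance, and
$$\|P_{>2^j}V(t)\|\le\|U(t)-U^j(t)\|+2^{-jk}\|V^j(t)\|_{H^k}\lesssim\|P_{>2^j}V_0\|+2^{-jk}\|P_{\le2^j}V_0\|_{H^k}.$$
Multiply by $2^{js}$, square, and sum over $j\ge J$, where $J\ge j_0$. This gives
$$\sup_{|t|\le\tau}\|P_{>2^J}V(t)\|_{H^s}^2\lesssim\int\langle\xi\rangle^{2s}\min\big(1,2^{-J}\langle\xi\rangle\big)^{2(k-s)}|\hat V_0(\xi)|^2\,d\xi.$$
Thus the solutions are uniformly bounded in $X^s$.

If $\mathcal B$ is compact, the right side tends to zero as $J\to\infty$, uniformly on $\mathcal B$. Combined with continuity in $L^2$, this gives continuity in $H^s$, both in time and with respect to the data. ∎

## 6. Colliding spin-poles

For Theorem B(i) it suffices to take $d=2$ and $\sigma=\operatorname{diag}(1,-1)$. Indeed, adding a constant diagonal block and conjugating by a constant unitary matrix embeds such solutions in any $\mathrm{Gr}$.

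We write the spin-pole ansatz of [BLL] in matrix form, so that poles may coincide. For simple poles and equation (1), see also [BKL, M]. The matrix $L$ below is the Lax matrix of the spin Calogero–Moser system [GH], and $\Theta$ is a Livšic characteristic function.

**Lemma 5.** Let $L$ be a real diagonal $N\times N$ matrix with distinct entries, and let $E\in\mathbb C^{2\times N}$ have no zero column. Suppose that $Z\in\mathbb C^{N\times N}$ satisfies
$$Z-Z^*=-iE^*E,\qquad ZL-LZ^*=-iE^*\sigma E. \tag{16}$$
Put $F=i(E^*\sigma-LE^*)$. Then for every real $t$ the spectrum of $Z+tL$ lies in the open lower half-plane, and
$$Q=\sigma+q+q^*,\qquad q(t,x)=E(Z+tL-x)^{-1}F,$$
is a smooth solution of (1) on $\mathbb R$.

*Proof.* The relations (16) persist when $Z$ is replaced by $Z+tL$, and they imply $[Z,L]=-FE$. By the first relation, the spectrum lies in the closed lower half-plane, and the eigenspace of a real eigenvalue lies in $\ker E$. Such an eigenspace is then $L$-invariant, so it contains a coordinate vector. This contradicts the assumption on $E$.

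Let $\mathcal R=(Z+tL-x)^{-1}$. The relations give
$$\mathcal RE^*E\mathcal R^*=\mathcal R^*E^*E\mathcal R=i(\mathcal R^*-\mathcal R),\qquad\mathcal RE^*\sigma E\mathcal R^*=i(L\mathcal R^*-\mathcal RL),\qquad\mathcal RFE\mathcal R=\mathcal RL-L\mathcal R. \tag{17}$$
Put $\Theta=1+iE\mathcal RE^*$. Expanding and using these three identities in turn yields
$$\Theta\Theta^*=1,\qquad\Theta\sigma\Theta^*=Q,\qquad q_x\Theta=\Theta_x\sigma+\Theta_t.$$
So $Q$ takes values in $\mathrm{Gr}$, and $\Theta_t\sigma\Theta^*=q_xQ-\Theta_x\Theta^*$. Adding the adjoint gives $Q_t=q_xQ+Qq_x^*$. Since $q_x=Q_x^+$, this is the second equation in (2). ∎

Fix $N\ge2$. For small $\alpha,\varepsilon>0$, let $\alpha_j=\alpha(1+j\varepsilon)$ for $1\le j\le N$. Let the $j$-th column of $E$ be $(\cos\alpha_j,\sin\alpha_j)^{\mathsf T}$, and set
$$L=\operatorname{diag}(\cos2\alpha_j),\qquad Z_{jk}=-\frac i2\,\frac{\sin2\alpha_j}{\sin(\alpha_j+\alpha_k)},\qquad\kappa=4\alpha^2\varepsilon.$$
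We have $(E^*E)_{jk}=\cos(\alpha_j-\alpha_k)$ and $(E^*\sigma E)_{jk}=\cos(\alpha_j+\alpha_k)$, so (16) follows from the addition formulas. The $j$-th row of $F$ is $i\sin2\alpha_j\,(\sin\alpha_j,-\cos\alpha_j)$, so $|F|\lesssim\alpha$.

**Lemma 6.** Let $k\ge0$ and $r>1/2$. For small $\alpha,\varepsilon$, with constants independent of them,
$$\|Q(-1/\kappa)-\sigma\|_{H^k}\lesssim\alpha,\qquad\qquad\|Q(0)\|_{\dot H^r}\gtrsim\alpha\,\varepsilon^{-(N-1)(r-1/2)}.$$

*Proof.* Let $\Delta=\operatorname{diag}(1,\dots,N)$ and $\mathbf 1=(1,\dots,1)^{\mathsf T}$. As $(\alpha,\varepsilon)\to0$,
$$L=\cos2\alpha-\kappa(\Delta+o(1)),\qquad Z=-\tfrac i2\mathbf 1\mathbf 1^{\mathsf T}+o(1). \tag{18}$$
The matrix $Z_*=\Delta-\frac i2\mathbf 1\mathbf 1^{\mathsf T}$ has spectrum in the open lower half-plane. Indeed, an eigenvector with a real eigenvalue would be orthogonal to $\mathbf 1$ and an eigenvector of $\Delta$, which is impossible. Up to a real multiple of the identity, $Z-L/\kappa$ equals $Z_*+o(1)$. Since $|F|\lesssim\alpha$, the first estimate follows.

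For the second, put $\theta_j=\tan\alpha_j$. Conjugation by $\operatorname{diag}(\cos\alpha_j)$ turns $Z$ into the matrix with entries $-i\theta_j/(\theta_j+\theta_k)$. Cauchy's determinant formula gives
$$|\det Z|=2^{-N}\prod_{j<k}\Big(\frac{\theta_j-\theta_k}{\theta_j+\theta_k}\Big)^2\lesssim\varepsilon^{N(N-1)}.$$
So $Z$ has an eigenvalue of size $O(1/\Lambda)$, where $\Lambda=\varepsilon^{-(N-1)}$. Consequently $Y(\xi)=e^{-i\xi Z}$ satisfies $|Y(\Lambda)|\gtrsim1$.

At $t=0$ we have $\hat q(\xi)=2\pi iEY(\xi)F$ for $\xi>0$. Expanding $FF^*$ with (16) gives $Z(1-L^2)-(1-L^2)Z^*=-iFF^*$. This and (16) imply
$$\partial_\xi\operatorname{tr}\big(Y(1-L^2)Y^*\big)=-|YF|^2,\qquad\partial_\xi|YF|^2=-|EYF|^2.$$
Integrating twice from infinity and using $1-L^2\gtrsim\alpha^2$, we get
$$\int_\Lambda^\infty(\xi-\Lambda)|EYF|^2\,d\xi=\operatorname{tr}\big(Y(\Lambda)(1-L^2)Y(\Lambda)^*\big)\gtrsim\alpha^2.$$
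Hence $\|Q(0)\|_{\dot H^r}^2\gtrsim\alpha^2\Lambda^{2r-1}$. ∎

### Proof of Theorem B(i)

We may assume $r<1$. Put $h=\kappa t_0$. We construct smooth solutions with
$$\|V(0)\|_{H^s}\lesssim\alpha h^{1/2-s}\simeq\alpha^{2-2s}\varepsilon^{1/2-s},\qquad\|V(t_0)\|_{H^r}\gtrsim\alpha\,\varepsilon^{-(N-1)(r-1/2)}. \tag{19}$$
This suffices. Since $s<1$, we can choose $b$ with $b(2-2s)>s-\frac12$, and then $N$ with $(N-1)(r-\frac12)>b$. Take $\alpha=\varepsilon^b$ and let $\varepsilon\to0$.

*The line.* By Lemma 6, the solution $U(t,x)=Q((t-t_0)/h,\,x/h)$ satisfies (19).

*The circle.* Put $y(x)=\frac2h\tan\frac x2$. Let $\tilde U$ be the global solution with the smooth datum $\tilde U_0(x)=Q(0,y(x))$. We have
$$\frac{dx\,dx'}{|e^{ix}-e^{ix'}|^2}=\frac{dy\,dy'}{|y-y'|^2},\qquad|e^{ix}-e^{ix'}|\le h|y-y'|.$$
The Gagliardo formula for the seminorm therefore gives $\|\tilde U_0\|_{\dot H^r(\mathbb T)}\gtrsim h^{1/2-r}\|Q(0)\|_{\dot H^r(\mathbb R)}$.

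It remains to estimate $\tilde U(-t_0)$. Put $\zeta=e^{ix}$ and
$$\Xi=(1+\tfrac{ih}2Z)^{-1},\qquad\Omega=\Xi(1-\tfrac{ih}2Z),\qquad\psi=\tfrac{ih}2E\,\Xi(1-\zeta\Omega)^{-1}.$$
The spectrum of $\Omega$ lies in the open unit disc, and
$$\mathcal R=(Z-y(x))^{-1}=\tfrac{ih}2(1+\zeta)\,\Xi(1-\zeta\Omega)^{-1}.$$
By (17), $QE\mathcal R=E\mathcal RL+iF^*\mathcal R^*$. Divide by $1+\zeta$, and note that $\mathcal R^*/(1+\zeta)$ has only negative frequencies. With $T=T_{\tilde U_0}$, we obtain for every $\gamma\in\mathbb C^{N\times2}$
$$T(\psi\gamma)=\psi L\gamma,\qquad S^*(\psi\gamma)=\psi\Omega\gamma.$$
Also $q(0,y(x))=(1+\zeta)\psi F$, so $S^*\tilde U_0^+=\psi(1+\Omega)F$. Formula (10) now gives, for $n\ge1$,
$$\widehat{\tilde U}(-t_0,n)=\tfrac{ih}2E\,\Xi\,(e^{it_0L}\Omega)^{n-1}e^{it_0L}(1+\Omega)F.$$
By (18),
$$e^{it_0L}\Omega=e^{it_0\cos2\alpha}\big(1-ih(Z_*+o(1))\big).$$
By Lyapunov's theorem, $-iZ_*$ has negative definite real part for some inner product on $\mathbb C^N$. In the corresponding operator norm, $e^{it_0L}\Omega$ has norm at most $1-ch$ for some $c>0$. Therefore
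$$|\widehat{\tilde U}(-t_0,n)|\lesssim\alpha he^{-chn},\qquad\text{so}\qquad\|\tilde U(-t_0)\|_{\dot H^s}\lesssim\alpha h^{1/2-s}.$$
Set $U(t)=\tilde U(t-t_0)$, and conjugate by a constant unitary matrix so that $U(0,0)=\sigma$. Since $s>1/2$, the seminorm then controls $\|V(0)\|_{H^s}$, and (19) holds. ∎

## 7. Generic behaviour on the line

We use a Baire category argument, following the strategy of Hani [H] and Gérard–Grellier [GG].

**Weak continuity.** For $U_0\in X^s$ with $s>1/2$, define $V^+(t,z)=\ell f_{t,z}$ as in (10).

Suppose that such data $V_{0,n}$ are bounded in $L^2$ and converge to $V_0$ in $L^2_{\rm loc}$. Then $T_n\to T$ strongly. For fixed $t$ and $z$, the vectors $f_n=(G+tT_n-z)^{-1}V_{0,n}^+$ are bounded in the graph norm of $G$. Any weak limit point solves $(G+tT-z)f=V_0^+$, so it equals $f_{t,z}$. Hence $V_n^+(t,z)\to V^+(t,z)$.

Smooth solutions conserve $\|V^+\|$, because $W$ is unitary. Approximating by smooth data, we find that $V^+(t)\in\mathcal H$ and $\|V^+(t)\|\le\|V_0^+\|$ in general. So the convergence above is weak convergence in $L^2$.

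Put $U(t)=\sigma+V^+(t)+V^+(t)^*$. This is the weak limit of the smooth solutions whose data tend to $U_0$. In particular it is the solution of [TT], which is defined by rational approximation. For any sequence as above,
$$\|V(t)\|_{H^r}\le\liminf_n\|V_n(t)\|_{H^r}, \tag{20}$$
where the norms may be infinite.

**Gluing.** Smooth data with $V_0$ of compact support are dense in $X^s$ and in $X^\infty$: approximate $V_0$ by test functions and apply $\operatorname{sgn}$. Fix such a datum $U_0$ and any $\tilde U_0\in X^\infty$. For large $\lambda$, set
$$U_0^\lambda=\operatorname{sgn}\big(U_0+\tilde V_0(\cdot-\lambda)\big).$$
The function $U_0^\lambda-U_0-\tilde V_0(\cdot-\lambda)$ is supported in $\operatorname{supp}V_0$. It tends to zero in every $H^k$ as $\lambda\to\infty$, because $\tilde V_0(\cdot-\lambda)\to0$ there with all its derivatives. Moreover $U_0^\lambda(\cdot+\lambda)\to\tilde U_0$ locally. By translation invariance and (20), for all $k\ge0$ and all $t$,
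$$\lim_{\lambda\to\infty}\|U_0^\lambda-U_0\|_{H^k}=\|\tilde V_0\|_{H^k},\qquad\liminf_{\lambda\to\infty}\|V^\lambda(t)\|_{H^r}\ge\|\tilde V(t)\|_{H^r}. \tag{21}$$

**Proof of Theorem B(ii).** For rational $t_0>0$ and integers $m\ge1$, consider
$$\{U_0\in X^s:\ \|V(t_0)\|_{H^{1/2+1/m}}>m\}.$$
This set is open by (20). It is dense by (21) and Theorem B(i). By Baire's theorem, the intersection of these countably many sets is a dense $G_\delta$, and its elements have the stated property. ∎

**Proof of Theorem C.** For integers $m\ge1$, let
$$\mathcal O_m=\{U_0\in X^\infty:\ \|V(t)\|_{H^{1/2+1/m}}>t^m\text{ for some }t>m\}.$$
This set is open by Theorem A. To prove that it is dense, choose $N$ with $(N-1)/m>3m+1$. Take $\alpha=\varepsilon$ and $\tilde U_0=Q(-1/\kappa)$, embedded in $\mathrm{Gr}$ as in §6.

By Lemma 6, $\tilde U_0\to\sigma$ in $X^\infty$ as $\varepsilon\to0$. At the time $t=1/\kappa=1/(4\varepsilon^3)$, the same lemma gives
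$$t^{-m}\|\tilde V(t)\|_{H^{1/2+1/m}}\gtrsim\varepsilon^{3m+1-(N-1)/m}\to\infty.$$
So $\mathcal O_m$ is dense by (21). Every datum in the dense $G_\delta$ set $\bigcap_m\mathcal O_m$ has the stated growth. ∎
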